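\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\A{\mathbb A}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\s{\mathfrak s}
\def\Gb{\overline\Gamma}\def\Gh{\widehat\Gamma}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fitt}{Fitt}

\begin{document}
\title{Algorithmic comparison of lattices in connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which decides, from finite presentations, whether two lattices in connected Lie groups are isomorphic. The Lie groups are not part of the input, and need be neither linear nor semisimple. Finite extensions are allowed, so all arithmetic groups are covered. We also solve the commensurability problem for the lattices in a fixed linear semisimple group without compact factors.
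\end{abstract}
\maketitle

\section{Introduction}

All Lie groups are real. Two definitions fix the setting.

\begin{definition}
A \emph{virtual lattice} is a group with a finite index subgroup isomorphic to a lattice in some connected Lie group.
\end{definition}

\begin{remark}
Virtual lattices are finitely presented, though not always residually finite. They include the arithmetic subgroups of all linear algebraic $\Q$--groups, the virtually polycyclic groups, and the fundamental groups of complete locally symmetric spaces of finite volume.
\end{remark}

\begin{definition}
The \emph{isomorphism problem} for a class of groups is to decide whether two finite presentations, promised to define groups in the class, define isomorphic groups. The \emph{commensurability problem} asks instead whether the groups have isomorphic subgroups of finite index.

An object is found \emph{by search} if it is known to exist, and candidates for it can be enumerated and verified. For instance, an isomorphism between two isomorphic finitely presented groups can be found by search.
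\end{definition}

Arzhantseva, Lafont and Minasyan \cite{ALM} record these two problems as open for lattices in a fixed semisimple Lie group. They ask specifically about both problems for uniform lattices of higher rank, and about commensurability for nonuniform lattices in $SO(n,1)$, $n\ge4$. We prove:

\medskip\noindent{\bf Theorem \ref{th:main}.} {\sl There is an algorithm which, given finite presentations of two virtual lattices, decides whether or not they are isomorphic.}

\medskip
The remaining questions are answered by:

\medskip\noindent{\bf Theorem \ref{th:comm}.} {\sl Let $G_0$ be a connected linear semisimple Lie group without compact factors. The commensurability problem for lattices in $G_0$ is solvable.}

\medskip
We give no bound on the running time of either algorithm.

\subsection{Context}

Earlier solutions of the isomorphism problem for lattices concern solvable groups or groups of rank one. Grunewald and Segal \cite{GS} treated nilpotent groups, and Segal \cite{Seg2} virtually polycyclic groups. Uniform lattices of rank one are word hyperbolic, and are covered by Sela \cite{Sela} and Dahmani and Guirardel \cite{DG1}. Finite volume hyperbolic manifolds are treated in \cite{DGr}, and finite volume manifolds of pinched negative curvature in \cite{DG2}. Finite quotients distinguish Fuchsian groups among all lattices \cite{BCR}, and according to a recent preprint \cite{Xu} they distinguish lattices in $PSL_2\C$ from each other. In higher rank there is no negative curvature, and finite quotients do not suffice \cite{Aka}.

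A virtual lattice is built from a virtually polycyclic normal subgroup and a product of semisimple lattices. Algorithms for these two layers do not by themselves give one for the whole group: Zimmermann \cite{Zim} showed that the isomorphism problem is unsolvable for extensions of free groups with finitely generated free abelian kernel.

Our starting point is Manning's algorithm \cite{Man} for finding a hyperbolic structure on a $3$--manifold. There rigidity makes the holonomy algebraic. A Dirichlet domain, built in exact arithmetic following Riley \cite{Ril}, then certifies discreteness and yields a presentation which can be compared with the given one. In this way geometry is recovered from a presentation. Scott and Short \cite{SS} used Manning's domains to bound the isomorphisms between closed hyperbolic $3$--manifold groups. We carry out both steps for all semisimple lattices. To pass through the cusps we use a semialgebraic variant of a Morse function of Gelander \cite{Gel}. Our treatment of extensions combines the orbit method of \cite{GS} with a finite orbit argument, which is used for finite kernels in \cite[Section 2.2]{DG1}.

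\subsection{Outline}

Three known theorems drive the algorithm. Call a Lie group \emph{adjoint} if it is connected and semisimple, with trivial center and no compact factors.

\begin{theorem}[Mostow, Prasad, Margulis \cite{Pra,Mar}]\label{th:rigid}
An isomorphism between irreducible lattices in adjoint groups $G$ and $G'$ extends to an isomorphism $G\to G'$, unless $G\cong G'\cong PSL_2\R$.
\end{theorem}

\begin{theorem}[Grunewald, Segal \cite{GS}]\label{th:gs}
Given equations for a $\Q$--group $\mathbf J\le GL_n$, formulas for a rational representation of $\mathbf J$ over $\Q$, and two rational vectors, one can decide whether the vectors lie in one $\mathbf J(\Z)$--orbit. The isomorphism problem for finitely generated nilpotent groups is solvable.
\end{theorem}

\begin{theorem}[Dahmani, Guirardel \cite{DG1}]\label{th:dg}
The isomorphism problem for word hyperbolic groups is solvable, and generators for their automorphism groups can be computed.
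\end{theorem}

Section \ref{sec:list} lists the irreducible lattices up to commensurability, as groups of algebraic matrices. Section \ref{sec:thick} computes their classifying spaces and the isometries between their quotients. Section \ref{sec:ext} compares two extensions of one group with virtually polycyclic kernels. In Section \ref{sec:structure} we recover the two layers of a virtual lattice from a presentation, and determine up to finite index which automorphisms of the upper layer lift. The main theorems are proved in Section \ref{sec:main}.

\section{A list of semisimple lattices}\label{sec:list}

\subsection{Computations with real algebraic numbers}

Semialgebraic sets are defined over the field $\A$ of real algebraic numbers. One can decide first order sentences about them, find their components, find a point over $\A$ in a nonempty one, and triangulate a compact one \cite{BPR}.

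We describe an adjoint group $G$ by structure constants in $\A$ for its Lie algebra $\g$. The basis is taken orthonormal for $-\kappa(\cdot,\theta\,\cdot)$, where $\kappa$ is the Killing form and $\theta$ a Cartan involution. Then $G=\Aut(\g)^0\le SL_n\R$ is semialgebraic and closed under transposition, and $K=G\cap SO(n)$ is a maximal compact subgroup. The symmetric space is $X=\{gg^T:g\in G\}$, with action $g\cdot x=gxg^T$ and base point $o=I$. Put $\|g\|^2=\operatorname{tr}(gg^T)$, so that $\|g^{-1}\|=\|g\|$ on $G$, and let $B_r=\{go:\|g\|\le r\}$.

\begin{definition}
An \emph{explicit lattice} is a torsion-free irreducible lattice $\Lambda\le G$ with entries in $\A$, together with an algorithm listing $\{\lambda\in\Lambda:\|\lambda\|\le r\}$ for each $r$.
\end{definition}

Membership of an algebraic matrix in an explicit lattice is decidable.

\subsection{Certifying lattices of rank one}

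Let $G$ have real rank one. Then $d(go,ho)$ is a strictly increasing function of $\|g^{-1}h\|$, so comparisons of distances are semialgebraic. Fix an Iwasawa decomposition $G=NAK$, with $A=\{a_y:y>0\}$ and $N=\exp(\mathfrak v\oplus\mathfrak z)$, where $\exp\mathfrak z$ is the center of $N$. With suitable scalings \cite{ADY},
\begin{equation}\label{eq:dist}
4y\cosh^2\tfrac12 d\bigl(o,\exp(v+z)a_yo\bigr)=(1+y+|v|^2)^2+|z|^2 .
\end{equation}
The Siegel set $\mathfrak S_m=\{na_yo:\|n\|\le m,\ y\ge1/m\}$ is semialgebraic, and its volume is bounded by a polynomial in $m$ depending only on $G$.

Let $S\ni1$ be a finite set of algebraic matrices in $G$ such that the points $so$ are distinct. For $x\in X$ let $S_x$ consist of those $s\in S$ minimizing $d(x,so)$, and put $D=\{x:1\in S_x\}$. We call $(S,m)$ a \emph{certificate} if the following decidable conditions hold.
\begin{enumerate}
\item[(C1)] If $x\in D$ and $s\in S_x$, then $S_{s^{-1}x}=s^{-1}S_x$.
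\item[(C2)] Each $s\in S$ lies in $S_x$ for some $x\in D$, and no $s\ne1$ fixes a point of $X$.
\item[(C3)] $D\subset k_1\mathfrak S_m\cup\dots\cup k_m\mathfrak S_m$ for some $k_1,\dots,k_m\in K$.
\end{enumerate}
The next lemma is a form of Poincar\'e's polyhedron theorem.

\begin{lemma}\label{lem:poincare}
If $(S,m)$ is a certificate, then $\Lambda=\langle S\rangle$ is an explicit lattice and $\vol(\Lambda\backslash X)\le m\vol(\mathfrak S_m)$.
\end{lemma}
\begin{proof}
Let $Z$ be the set of pairs $(x,T)$, where $T=\lambda S_{\lambda^{-1}x}$ for some $\lambda\in\Lambda$ with $\lambda^{-1}x\in D$. By (C1), $T=\mu S_{\mu^{-1}x}$ for every $\mu\in T$. Distinct pairs over $x$ therefore have disjoint sets $T$.

For $y$ near $x$, let $T_y$ consist of those $\mu\in T$ minimizing $d(y,\mu o)$. If $\mu\in T_y$, then $S_{\mu^{-1}y}\subset S_{\mu^{-1}x}=\mu^{-1}T$ by continuity. Hence $\mu S_{\mu^{-1}y}=T_y$, and $(y,T_y)\in Z$. The local sections $y\mapsto(y,T_y)$ make $Z$ a Hausdorff manifold, locally isometric to $X$, on which $\Lambda$ acts.

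The map $x\mapsto(x,S_x)$ is continuous on $D$, and $Z=\Lambda\tilde D$ for its image $\tilde D$. The set $D$ is star-shaped about $o$, and $\tilde D$ meets $s\tilde D$ for each $s\in S$ by (C1) and (C2). So $Z$ is connected. The function $(x,T)\mapsto d(x,To)$ is $1$--Lipschitz, and each sublevel set is the union of the translates of a compact set. So $Z$ is complete. Thus $Z\to X$ is a covering, and hence a bijection.

In particular $\Lambda D=X$. The only pair over $\lambda o$ is $(\lambda o,\{\lambda\})$, so $\lambda o\in\mu D$ implies $\lambda=\mu$. Since $D$ is a neighborhood of $o$, the group $\Lambda$ is discrete, and (C3) bounds its covolume. An element of finite order is conjugate to one fixing some $x\in D$. That one preserves $S_x\ni1$, so it lies in $S$ and is trivial by (C2). Finally, find by search a finite $F\subset\Lambda$ with $B_r\subset FD$. Then $F$ contains every $\lambda$ with $\|\lambda\|\le r$.
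\end{proof}

\begin{lemma}\label{lem:cert}
Every torsion-free lattice $\Lambda\le G$ with entries in $\A$ is generated by a certificate.
\end{lemma}
\begin{proof}
Let $\Lambda_x$ consist of those $\lambda\in\Lambda$ minimizing $d(x,\lambda o)$. Let $D_0=\{x:1\in\Lambda_x\}$ be the Dirichlet domain, and put $S=\bigcup_{x\in D_0}\Lambda_x$. This set generates $\Lambda$.

By \cite{GR} there is a locally finite invariant family of disjoint horoballs, missing $o$, whose complement lies within some distance $c$ of $\Lambda o$. Moreover, if we conjugate by $K$ so that one of them is $\{y\ge y_0\}$, then $\Lambda\cap N$ is a cocompact lattice in $N$. If $x\in D_0$ lies at depth $t$ in a horoball, then $d(o,x)\le t+c$, so the geodesic from $o$ to $x$ enters that horoball within distance $c$ of $o$. Hence $D_0$ meets only finitely many horoballs. Outside them it is bounded.

Let $x=\exp(v+z)a_yo\in D_0$ lie in one of these horoballs. Translating $x$ by $\Lambda\cap N$ cannot decrease (\ref{eq:dist}). Choose $c'$ so that every orbit of $\Lambda\cap N$ on $N$ has a point with $|v|,|z|\le c'$, and every orbit of its center has a point with $|z|\le c'$. Central translations do not change $v$, so $|z|\le c'$. General translations give $|v|^2\le c'^2+c'$. This proves (C3) for $D_0$. It also shows that the vertical projections of these points $x$ to the bounding horospheres form a bounded set.

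If $\lambda\in\Lambda_x$ with $x\in D_0$, then $\lambda^{-1}x\in D_0$. Projection is equivariant, so $\lambda$ carries a point of a fixed bounded set into that set. Thus $S$ is finite.

If $x\notin D_0$, let $p$ be the last point of $D_0$ on the geodesic from $o$ to $x$. Points just beyond $p$, and hence $x$ itself, are nearer to $\lambda o$ than to $o$ for some $\lambda\in\Lambda_p\subset S$. So $D=D_0$, and $S_x=\Lambda_x$ on $D$. Conditions (C1) and (C2) follow.
\end{proof}

\subsection{Listing the candidates}

\begin{theorem}\label{th:list}
There is an algorithm enumerating explicit lattices, such that every irreducible lattice in an adjoint group is commensurable with one of them.
\end{theorem}
\begin{proof}
First list the lattices generated by certificates. Next list the Lie rings $\h$ on $\Z^d$ such that $\h\otimes\Q$ is simple, and write $\h\otimes\R=\g\oplus\mathfrak c$ with $\mathfrak c$ the largest compact ideal. When $\g\ne0$, take the elements of $\Aut(\h)\cap\Aut(\h\otimes\R)^0$ congruent to $I$ modulo $3$. By the theorems of Minkowski and of Borel and Harish-Chandra, they project injectively onto a torsion-free irreducible lattice in $\Aut(\g)^0$. They act isometrically on $\mathfrak c$, so a bound on the norm of the projection bounds their integer entries. The lattice is therefore explicit.

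In rank at least two, the second list suffices by Margulis' arithmeticity theorem \cite{Mar}. It also suffices for $PSL_2\R$, since it contains a free group and a closed surface group. In the other groups of rank one, rigidity implies that each lattice has a conjugate with entries in $\A$ \cite{GR,Rag}. Apply Lemma \ref{lem:cert} to a torsion-free subgroup of finite index.
\end{proof}

\section{A procedure for comparing semisimple lattices}\label{sec:thick}

Let $\Lambda\le G$ be an explicit lattice of any rank. For $x=go$ put
\[q_\lambda(x)=\|g^{-1}\lambda g-I\|^2 .\]
Compute a rational $\epsilon\in(0,10^{-4}]$ with $q_\lambda(o)\ge\epsilon$ for all $\lambda\ne1$. Define
\[\psi(x)=\sum_u\max\bigl(0,\ \epsilon/q_u(x)-1\bigr)^3,\qquad Y=\{\psi\le1\},\]
where $u$ runs over the nontrivial unipotent elements of $\Lambda$. Only elements with $\|u-I\|\le r^2$ contribute on $B_r$. So $\psi$ is invariant and $C^2$, and $Y\cap B_r$ is a semialgebraic set which we can compute. Note that $Y$ contains every $x$ with $q_\lambda(x)\ge\epsilon$ for all $\lambda\ne1$.

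\begin{lemma}\label{lem:morse}
$Y$ is contractible and $\Lambda\backslash Y$ is compact.
\end{lemma}
\begin{proof}
For each $\delta>0$, the set where $q_u\ge\delta$ for all nontrivial unipotent $u\in\Lambda$ is compact modulo $\Lambda$. This is a theorem of Kazhdan and Margulis; see \cite[Theorem 1.12 and Chapter XI]{Rag}. So $\psi$ is proper on $\Lambda\backslash X$. If $\psi$ has no positive critical value, its gradient flow gives a deformation retraction of $X$ onto $Y$.

Suppose $\psi(go)>0$, and consider the elements $g^{-1}ug$ with $q_u(go)<\epsilon$. For matrices $a,b$ within $1/100$ of $I$ we have $\|[a,b]-I\|\le\frac12\|b-I\|$. By discreteness, all sufficiently long iterated commutators of our elements are trivial. They therefore generate a nilpotent group, which is unipotent because its generators are. This group lies in $N$ for some Iwasawa decomposition $G=NAK$.

Take $\xi$ in the open positive chamber of the Lie algebra of $A$. It is a symmetric matrix, with eigenvalues $\xi_i$ say. In an orthonormal eigenbasis, the entry $m_{ij}$ of $g^{-1}ug-I$ vanishes unless $\xi_i>\xi_j$. So
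\[q_u(g\exp(t\xi)o)=\sum e^{-2t(\xi_i-\xi_j)}m_{ij}^2\]
has negative derivative for each contributing $u$. Hence $go$ is not a critical point.
\end{proof}

\begin{lemma}\label{lem:complex}
There is an algorithm to find a number $r$ with $Y\subset\Lambda B_r$, a finite aspherical simplicial complex $L$, and an isomorphism $\pi_1L\to\Lambda$.
\end{lemma}
\begin{proof}
Find by search $r\ge n$ and a finite $F\subset\Lambda$ with $Y\cap B_{r+1}\subset FB_r$. These exist by cocompactness. The set $Y\cap\Lambda B_r$ is then open and closed in $Y$, and it contains $o$, so it equals $Y$. Since $Y$ is connected, $\Lambda$ is generated by the elements with $\lambda B_r\cap B_r\ne\emptyset$. These have norm at most $r^2$.

Find by search a finite cover of $B_r$ by small open Euclidean balls $U\subset X$, each disjoint from its other translates. Let $b_U\ge0$ be a continuous semialgebraic function, positive exactly on $U$. The invariant map
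\[\beta(x)=\Bigl(\sum_\lambda b_U(\lambda\cdot x),\ \sum_\lambda b_U(\lambda\cdot x)\,(\lambda\cdot x)\Bigr)_U\]
is semialgebraic on $B_r$. If an orbit meets $U$, then $\beta$ determines the point where it does so. Thus $\beta(Y\cap B_r)$ is homeomorphic to $\Lambda\backslash Y$. Triangulate it to get $L$, and find a surjection $\pi_1L\to\Lambda$ by search. This is an isomorphism, since $\pi_1L\cong\Lambda$ and finitely generated linear groups are Hopfian.
\end{proof}

In particular we have a presentation of $\Lambda$, and its finite index subgroups are explicit. Call an isomorphism of lattices \emph{geometric} if it extends to the ambient groups.

\begin{theorem}\label{th:geom}
There is an algorithm which, given explicit lattices $\Lambda\le G$ and $\Lambda'\le G'$, produces a finite list of geometric isomorphisms $\Lambda\to\Lambda'$ containing every one up to inner automorphisms. One can also decide whether an automorphism of $\Lambda$ is inner.
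\end{theorem}
\begin{proof}
Use the same $\epsilon$ for both lattices, and compute $r$ with $Y'\subset\Lambda'B_r$. A geometric isomorphism is conjugation by a Lie algebra isomorphism $h\colon\g\to\g'$. Since Cartan involutions are conjugate, $h=gk$ with $g\in G'$ and $k$ orthogonal. For $\lambda'=h\lambda h^{-1}\ne1$ we have
\[q_{\lambda'}(go)=\|k\lambda k^{-1}-I\|^2\ge\epsilon,\]
so $go\in Y'$. After multiplying $h$ by an element of $\Lambda'$ we may assume $\|g\|\le r$, and then $\|h\lambda h^{-1}\|\le r^2\|\lambda\|$.

This leaves finitely many choices for the images of the generators of $\Lambda$. For each choice the existence of $h$ is a first order sentence. By Borel density $h$ is unique, and so algebraic, and we can test whether $h^{-1}\Lambda'h\subset\Lambda$. In the same way an automorphism of $\Lambda$ is induced by at most one element of $G$, which we can find and test for membership in $\Lambda$.
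\end{proof}

\section{Comparing extensions with polycyclic kernel}\label{sec:ext}

In this section an \emph{extension} of a finitely presented group $\Sigma$ is a surjection $E\to\Sigma$ with virtually polycyclic kernel. It is given by presentations of all three groups and the maps between them. Two extensions are \emph{isomorphic over $\Sigma$} if some isomorphism $E_1\to E_2$ commutes with the surjections.

We use the algorithms of \cite{BCRS} for virtually polycyclic groups. They solve the membership problem, test for torsion, and give presentations of subgroups, kernels, Fitting subgroups, and the finite index subgroup $R^a\le R$ generated by $a$-th powers.

Call a finitely generated torsion-free nilpotent group $N$ \emph{additive} if $\log N$ is an additive subgroup of its Mal'cev Lie algebra.

\begin{lemma}\label{lem:nilp}
There is an algorithm to decide whether two extensions of a group $Q$ with additive kernels are isomorphic over $Q$.
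\end{lemma}
\begin{proof}
By Theorem \ref{th:gs} we may identify both kernels with one group $N$. Let $\mathbf N$ be the corresponding unipotent $\Q$--group, and let $Q=\langle x_1,\dots,x_k\mid w_1,\dots,w_l\rangle$. Lifts $e_i$ of the $x_i$ to an extension determine automorphisms $\theta_i$ of $N$ and elements $u_j=w_j(e)\in N$. The resulting point
\[d(e)=(\theta,u)\in\mathbf D=\Aut(\mathbf N)^k\times\mathbf N^l\]
determines a presentation of the extension. The group $\mathbf J=\mathbf N^k\rtimes\Aut(\mathbf N)$ acts algebraically on $\mathbf D$ by
\[\alpha\cdot(\theta,u)=(\alpha\theta_i\alpha^{-1},\ \alpha(u_j)),\qquad
n\cdot(\theta,u)=(c_{n_i}\theta_i,\ w_j(n\theta)w_j(\theta)^{-1}u_j).\]
Here $c$ denotes conjugation, and the words are evaluated in $\mathbf N\rtimes\Aut(\mathbf N)$. For $n\in N^k$ we have $d(ne)=n\cdot d(e)$. Thus $\alpha\in\Aut(N)$ extends to an isomorphism with $e_i\mapsto n_ie_i'$ exactly when $\alpha\cdot d(e)=n\cdot d(e')$. So we must decide whether $d(e)$ and $d(e')$ lie in one orbit of $N^k\rtimes\Aut(N)$.

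Take coordinates on $\mathbf N$ from a $\Z$--basis of $\log N$ adapted to the lower central series of the Lie algebra, and weight each coordinate by its depth. The group $\mathbf N\rtimes\Aut(\mathbf N)$ acts faithfully on the polynomials whose weighted degree is at most the nilpotency class. Those polynomials which are integral on $N$ have a $\Z$--basis of products of binomial coefficients. They include the coordinates, so the stabilizer of this $\Z$--module is exactly $N\rtimes\Aut(N)$. Using $k$ copies, we get a matrix form of $\mathbf J$ with $\mathbf J(\Z)=N^k\rtimes\Aut(N)$. Its equations are found by elimination.

The translates of the coordinate functions of $\mathbf D$ span a computable finite dimensional module. Evaluation embeds $\mathbf D$ equivariantly in its dual, and Theorem \ref{th:gs} applies.
\end{proof}

For trivial $\Sigma$ the following is Segal's theorem \cite{Seg2}.

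\begin{theorem}\label{th:ext}
There is an algorithm to decide whether two extensions $E_1,E_2$ of $\Sigma$ are isomorphic over $\Sigma$.
\end{theorem}
\begin{proof}
Let $R_i$ be the kernels. Find by search positive integers $a,b,c$, the same for $i=1,2$, such that
\begin{enumerate}
\item $F_i=\Fitt(R_i)^a$ is torsion-free;
\item $N_i=\exp(bL_i)$ is a subgroup of $F_i$, where $L_i$ is the $\Z$--span of $\log F_i$;
\item $A_i=(R_i/N_i)^c$ is free abelian.
\end{enumerate}
These exist \cite[Chapters 2 and 6]{Seg1}, and (2) amounts to the integrality of certain polynomials. The group $N_i$ is additive, characteristic in $R_i$, and of finite index in $\Fitt(R_i)$. Put $Q_i=E_i/N_i$, and let $\sigma_i$ be its representation on $N_i^{ab}\otimes\C$.

Let $\chi$ run over the eigencharacters of $\sigma_i|A_i$. We claim that $x\mapsto(\log|\chi(x)|)_\chi$ embeds $A_i$ discretely. Bounded eigenvalues allow only finitely many integral characteristic polynomials, so the image is discrete. By Kronecker's theorem, an element of the kernel has a power acting unipotently. The elements of $A_i$ acting unipotently have a nilpotent normal preimage in $R_i$. They therefore form a finite subgroup of $A_i$, which is trivial. This proves the claim.

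There are two consequences. First, by approximating the embedding numerically, we can list the finitely many elements of $A_i$ whose eigenvalues lie in a given finite set of algebraic numbers. Second, the centralizer $C$ of $A_1$ in $Q_1$ has finite index, since $Q_1$ permutes the eigencharacters. Compute generators for $C$.

An isomorphism $E_1\to E_2$ over $\Sigma$ induces $\eta\colon Q_1\to Q_2$, with $\eta(A_1)=A_2$ and $\sigma_2\eta$ equivalent to $\sigma_1$. For each generator $y$ of $Q_1$ or of $C$ there are finitely many possibilities for the coset $y'A_2$ containing $\eta(y)$. Suppose $y\in C$ and $\eta(y)=y'x$. Then $y'$ centralizes $A_2$, so every eigenvalue of $\sigma_2(x)$ is the quotient of an eigenvalue of $\sigma_1(y)$ by one of $\sigma_2(y')$. This leaves a computable finite set of possibilities for $\eta|C$.

Fix the cosets and the values on $C$, discarding choices which are inconsistent modulo $A_2$. The homomorphisms $Q_1\to Q_2$ with these data are the solutions of a system of linear equations over $\Z$. Any two differ by an element of $Z^1(Q_1/C;A_2)$, and coboundaries correspond to conjugation by $A_2$. Since $H^1(Q_1/C;A_2)$ is finite, we can list the solutions up to conjugation by $A_2$. Such conjugations lift to automorphisms of $E_2$ over $\Sigma$.

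Keep those $\eta$ which restrict to isomorphisms $R_1/N_1\to R_2/N_2$. Each of them identifies $Q_1$ with $Q_2$. Then $E_1$ and $E_2$ are isomorphic over $\Sigma$ exactly when they are isomorphic over $Q_2$ for one of these identifications. Apply Lemma \ref{lem:nilp}.
\end{proof}

\section{Recovering the structure of a virtual lattice}\label{sec:structure}

Let $\Gamma$ be a virtual lattice, and let $\Gamma_H$ be a normal subgroup of finite index which is a lattice in a connected Lie group $H$. We use $H$ in proofs only, and the algorithms never see it. Let $G$ be the largest adjoint quotient of $H$. We need the following results of Auslander, Wang and Mostow; see \cite[Lemma 3.9]{Mos} and \cite{Geng}.

\begin{theorem}\label{th:her}
The image of $\Gamma_H$ in $G$ is a lattice. If $H$ has no nontrivial compact connected normal subgroup, then its nilradical is simply connected and meets $\Gamma_H$ in a lattice.
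\end{theorem}

\subsection{The radical and the factors}

Let $K_0$ be the largest compact connected normal subgroup of $H$. Let $U$ be the nilradical of $H/K_0$, with Lie algebra $\mathfrak u$, and put $H''=(H/K_0)/U$. By Theorem \ref{th:her}, the image $\Gamma''$ of $\Gamma_H$ in $H''$ is discrete. The Lie algebra of $H''$ is reductive, so the kernel of $H''\to G$ is the product of a compact normal subgroup and the center. Its intersection $R''$ with $\Gamma''$ is therefore finitely generated abelian modulo a finite normal subgroup. Also the elements of $R''$ have finite $\Gamma''$--conjugacy classes. Shrink $\Gamma_H$ so that it centralizes $R''$.

It follows that the kernel of $\Gamma_H\to G$ is virtually polycyclic. By Borel density, a lattice in $G$ has trivial centralizer and no nontrivial virtually solvable normal subgroup. So $\Gamma$ has a largest virtually solvable normal subgroup $R$. It is virtually polycyclic, and $R\cap\Gamma_H$ is the kernel of $\Gamma_H\to G$. Put $\Gb=\Gamma/R$. Finite index subgroups of $\Gb$ have trivial centralizers, since $\Gb$ has no nontrivial finite normal subgroup.

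Choose a $\Gamma$--invariant series in $R$ whose quotients are finite or free abelian. Let $V$ be the sum of the free abelian quotients, tensored with $\C$. By the Schreier refinement theorem, the character of $V$ does not depend on the series. By the previous paragraphs, it agrees on $\Gamma_H$ with the character of the $H$--module
\[W=(\mathfrak u\otimes\C)\oplus(\text{a trivial module}).\]

We can write $G=G_1\times\dots\times G_k$, with $k\ge0$, so that the image of $\Gamma_H$ contains with finite index a product of irreducible lattices in the $G_i$. Let $\Theta$ have finite index in any such product. By Borel density and irreducibility, the centralizers in $\Theta$ of its normal subgroups are the groups $\Theta\cap\prod_{i\in I}G_i$. The minimal nontrivial ones are the $\Theta\cap G_i$. So the factors are determined up to finite index by the abstract group $\Gb$, and $\Gb$ permutes them up to finite index.

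\begin{lemma}\label{lem:radical}
There is an algorithm which, from a presentation of $\Gamma$, computes a presentation of $R$, its inclusion in $\Gamma$, and a normal subgroup $\Lambda=\Lambda_1\times\dots\times\Lambda_k$ of finite index in $\Gb$, with each $\Lambda_i$ identified with an explicit lattice.
\end{lemma}
\begin{proof}
We first enumerate the extensions, with polycyclic kernel, of products $\Lambda$ of finite index subgroups of the lattices in Theorem \ref{th:list}. Lemma \ref{lem:complex} gives a finite aspherical complex $L$ for $\Lambda$. Collapsing a maximal tree gives a presentation $\langle x_i\mid w_j\rangle$. Each $3$--cell gives an identity $\prod_t f_tw_{j_t}^{\pm1}f_t^{-1}=1$ in the free group $F$ on the $x_i$.

Take a polycyclic group $P$, automorphisms $\theta_i$, and elements $u_j\in P$ such that $w_j(\theta)$ is conjugation by $u_j$. In $P\rtimes F$ the elements $z_j=u_j^{-1}w_j$ centralize $P$, and so does their normal closure $Z$. Put $E=(P\rtimes F)/Z$. Every extension of $\Lambda$ with kernel $P$ has this form, but we must test whether $P$ injects in $E$.

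The projection $Z\to F$ is a crossed module generated by the $z_j$. By Whitehead's theorem \cite{Wh} it is a quotient of the free crossed module $\pi_2(L^{(2)},L^{(1)})\to F$. Its kernel $Z\cap P$ is thus the image of $\pi_2L^{(2)}$, a module generated by the boundaries of the $3$--cells. So $P$ injects exactly when $\prod_t f_tz_{j_t}^{\pm1}f_t^{-1}=1$ for each $3$--cell. This can be checked in $P\rtimes F$.

Now find by search a normal subgroup $\Gamma_0$ of finite index in $\Gamma$ and an isomorphism with some $E$ passing the test. To see that one exists, let $R_1$ be a characteristic polycyclic subgroup of finite index in $R$. The centralizer of $R/R_1$ has finite index in $\Gamma$, and it meets $R$ in a polycyclic group. Its image in $\Gb$ contains with finite index a product of the required kind, by Theorem \ref{th:list}. Intersecting conjugates of the factors makes the product normal.

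We have $P=R\cap\Gamma_0$, and $R$ is the kernel of the action of $\Gamma$ on $\Lambda=\Gamma_0/P$. So a coset of $\Gamma_0$ meets $R$ exactly when it acts on $\Lambda$ by inner automorphisms, which Theorem \ref{th:geom} decides. This gives a transversal for $P$ in $R$, and a presentation of $R$ follows by search.
\end{proof}

\subsection{Fuchsian factors}

Number the $\Lambda_i$ to match the $G_i$, and let $p_i\colon H\to G_i$ be the projections. Call $\Lambda_i$ \emph{Fuchsian} if $G_i\cong PSL_2\R$. For the other factors, Theorem \ref{th:rigid} identifies the explicit lattice structure with the one given by $p_i$. Fuchsian factors are of two kinds, illustrated by $\Z^2\times SL_2\Z$ and $\Z^2\rtimes SL_2\Z$.

\begin{definition}
A Fuchsian factor $\Lambda_i$ is \emph{loose} if $R$ has a finite index subgroup whose centralizer in $\Gamma$ has image in $\Gb$ containing a finite index subgroup of $\Lambda_i$.

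A \emph{pinning} of $\Lambda_i$ is an isomorphism $\tau$ from a finite index subgroup of $\Lambda_i$ to a lattice in $PSL_2\R$, such that on some finite index subgroup of $\Gamma$ the pullback of $\Ad\circ\tau$ is a composition factor of $V\otimes V^*$.
\end{definition}

Both notions depend only on $\Gamma$. A loose factor has no pinning, because an element centralizing a finite index subgroup of $R$ acts trivially on $V$.

Fix a Levi subalgebra of the Lie algebra $\h$ of $H$, and let $\s_i$ be its ideal corresponding to $G_i$. Let $J$ be the set of Fuchsian indices for which $\s_i$ is an ideal of $\h$. Put $p_J=(p_i)_{i\in J}$ and $M_H=\Gamma_H\cap\ker p_J$.

\begin{lemma}\label{lem:omega}
Some subgroup $\Omega\le\Gamma_H$ centralizes $M_H$ and has image of finite index in $p_J(\Gamma_H)$. It can be chosen so that only finitely many commutators $[\gamma,\gamma']$ arise from $\gamma,\gamma'\in\Omega$ with $p_J(\gamma)\in G_i$, $p_J(\gamma')\in G_j$ and $i\ne j$.
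\end{lemma}
\begin{proof}
Let $S$ be the connected subgroup with Lie algebra $\bigoplus_J\s_i$. Its centralizer is $C=\ker p_J$, and $H=SC$. Since $p_J(\Gamma_H)$ is discrete, $M_H$ is a lattice in $C$. It is then also a lattice in its normalizer $T$ in $C$ \cite[Theorem 1.13 and Lemma 1.6]{Rag}. So $T/M_H$ is a compact group, and $T^0M_H$ has finite index in $T$. The connected group $T^0$ centralizes the discrete group $M_H$. Since $\Gamma_H\subset ST$, the group $\Omega=\Gamma_H\cap ST^0$ satisfies the first assertion.

Write $\gamma=st$ and $\gamma'=s't'$. The elements $s,s'$ lie in different simple factors of $S$ modulo its center, so they commute and $[\gamma,\gamma']=[t,t']$. The subgroup $T^0\cap M_H$ is central and cocompact in $T^0$, so these commutators lie in a compact set. They also lie in $\Gamma_H$.
\end{proof}

\begin{lemma}\label{lem:pin}
If $i\in J$, then $\Lambda_i$ is loose. For any other Fuchsian factor $p_i$ gives a pinning, and every pinning agrees with $p_i$ on a finite index subgroup, up to an automorphism of $PSL_2\R$.
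\end{lemma}
\begin{proof}
The group $M_H$ contains $R\cap\Gamma_H$, and it projects to a lattice in $\prod_{i\notin J}G_i$. As $\Omega$ centralizes $M_H$, its image in $G$ lies in $\prod_JG_i$. The first claim now follows from Lemma \ref{lem:omega}.

Let $i\notin J$ be Fuchsian. The algebra $\s_i$ acts trivially on the Lie algebra of $K_0$, and it maps to an ideal in that of $H''$. If it acted trivially on $\mathfrak u$, complete reducibility would make it an ideal of $\h$. So it acts nontrivially on some composition factor $W_1$ of $W$. The radical of $\h$ acts on $W_1$ by scalars. Hence the image of $\s_i\otimes\C$ in $W_1\otimes W_1^*$ is a submodule isomorphic to $\Ad\circ p_i$, and $p_i$ gives a pinning.

Let $\tau$ be any pinning. On some $\Gamma_1\le\Gamma_H$ of finite index, $\Ad\circ\tau$ is a subquotient of an irreducible $H$--module. That module is a product $W_n\otimes W_c$ of irreducible modules for the noncompact and compact parts of the Levi subalgebra, with the radical acting by scalars.

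Every $\Gamma_1$--invariant subspace is invariant under the noncompact part, by Furstenberg's proof of Borel density. Indeed, its orbit in the Grassmannian carries an invariant probability measure, and by Poincar\'e recurrence every one-parameter subgroup acting unipotently fixes the support. So the subquotient is $W_n\otimes W'$, where $\Gamma_1$ has bounded image in $PGL(W')$.

Now $\Ad\circ\tau$ is projectively unbounded and has dimension three, so $\dim W_n=3$ and $\dim W'=1$. Its projectivization therefore extends to a continuous homomorphism $G\to PGL(W_n)$. By Borel density the image is $PSL_2\R$. This homomorphism is nontrivial on $G_i$, so it is projection to $G_i$ followed by an isomorphism.
\end{proof}

We can now decide which Fuchsian factors are loose. Search simultaneously for a witness of looseness, and for a pinning whose image is generated by a certificate. The condition on composition factors is checked by linear algebra over algebraic numbers. If $\Lambda_i$ is not loose, the traces of $\Ad\circ p_i$ are sums of eigenvalues of integer matrices. So this pinning has a conjugate with entries in $\A$, and the second search succeeds by Lemma \ref{lem:cert}.

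Call all factors which are not loose \emph{rigid}. For each rigid factor we have computed an embedding of a finite index subgroup as an explicit lattice. It is determined by $\Gamma$, up to restriction and geometric isomorphism. From now on ``geometric'' refers to these embeddings.

\subsection{Admissible isomorphisms}

Let $\Delta_i$ be the image in $\Aut(\Lambda_i)$ of the normalizer of $\Lambda_i$ in $\Gb$. It is a finite extension of $\Lambda_i$, and we can compute a presentation since inner automorphisms are recognizable. An automorphism of $\Lambda_i$ which is trivial on a finite index subgroup is trivial. So $\Delta_i$ does not depend on the choice of $\Lambda$.

The group $\Gb$ acts faithfully on $\Delta=\prod\Delta_i$, and we regard it as a subgroup of $\Aut(\Delta)$. Use primes for a second virtual lattice $\Gamma'$. Every isomorphism $\Gb\to\Gb'$ is conjugation by the isomorphism $\Phi\colon\Delta\to\Delta'$ which it induces, and $\Phi$ carries factors to factors.

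\begin{definition}
An isomorphism $\Delta_i\to\Delta_j'$ is \emph{admissible} if both factors are loose, or if both are rigid and it is geometric on a finite index subgroup. An isomorphism $\Gb\to\Gb'$ is \emph{admissible} if every component of $\Phi$ is.
\end{definition}

By Theorem \ref{th:rigid} and Lemma \ref{lem:pin}, every isomorphism $\Gamma\to\Gamma'$ induces an admissible one. Let $\mathcal A(\Gamma)$ be the group of admissible automorphisms of $\Gb$.

\begin{lemma}\label{lem:adm}
There is an algorithm to decide whether an admissible isomorphism $\Gb\to\Gb'$ exists, to find one if so, and to compute generators of $\mathcal A(\Gamma')$.
\end{lemma}
\begin{proof}
We first do this for single factors. Loose $\Delta_i$ are word hyperbolic, so Theorem \ref{th:dg} applies. For rigid ones, let $\Delta_i(m)$ be the intersection of the subgroups of index at most $m$. Take $m$ so large that $\Delta_i(m)$ and $\Delta_j'(m)$ lie in our explicit lattices. The admissible isomorphisms correspond to the geometric isomorphisms $\Delta_i(m)\to\Delta_j'(m)$ which conjugate $\Delta_i\le\Aut\Delta_i(m)$ onto $\Delta_j'$. Theorem \ref{th:geom} lists these. They are finite in number modulo inner automorphisms.

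Let $\Gh$ be the group of automorphisms of $\Delta$ whose restriction to each factor is the restriction of some element of $\Gb$. In each $\Gb$--orbit $O$ of factors, identify all members with one member $\Delta_O$ by elements of $\Gb$. The stabilizer of a factor induces exactly its inner automorphisms, so
\[\Gh=\prod_O\Delta_O\wr\operatorname{Sym}(O).\]
This group contains $\Gb$ with finite index.

Let $\mathcal B$ be the set of factorwise admissible $\Phi\colon\Delta\to\Delta'$ conjugating $\Gh$ onto $\Gh'$. We seek those which also conjugate $\Gb$ onto $\Gb'$. An element of $\mathcal B$ matches the orbits, and its components on one orbit agree up to inner automorphisms. So modulo $\Gh'$ it is given by a size-preserving matching of the orbits, together with one admissible isomorphism $\Delta_O\to\Delta_{O'}'$ for each matched pair. Conversely, all such data give elements of $\mathcal B$.

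By the first paragraph we can find some $\Phi_0\in\mathcal B$ or show that there is none. We can also list generators for the corresponding group $\mathcal B'$ of automorphisms of $\Delta'$, and $\mathcal B=\mathcal B'\Phi_0$. The group $\mathcal B'$ permutes the finitely many subgroups of $\Gh'$ of any given index, and this action is computable by coset enumeration. Test whether $\Phi_0\Gb\Phi_0^{-1}$ lies in the orbit of $\Gb'$. The stabilizer of $\Gb'$ is $\mathcal A(\Gamma')$, and Schreier's lemma gives generators for it.
\end{proof}

The next theorem is where virtual lattices differ from general extensions, such as those of \cite{Zim}.

\begin{theorem}\label{th:lift}
The automorphisms of $\Gb$ induced by $\Aut(\Gamma)$ form a subgroup of finite index in $\mathcal A(\Gamma)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:pin}, $J$ is the set of loose indices, so it is $\Gamma$--invariant. Let $\Pi$ and $M$ be the image and kernel of the action of $\Gamma$ on $\prod_J\Lambda_i$. Then $M\cap\Gamma_H=M_H$. The centers $Z$ of $M$ and $Z_H$ of $M_H$ lie in $R$, so they are finitely generated.

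A finite index subgroup of $\Omega$ acts trivially on $M/M_H$, as well as on $M_H$. Its action on $M$ is given by a homomorphism to $Z^1(M/M_H;Z_H)$. Since $H^1(M/M_H;Z_H)$ is finite, a smaller finite index subgroup acts on $M$ by conjugations by elements of $Z_H$. Multiplying its elements by suitable elements of $Z_H$ makes them centralize $M$. This changes neither their images in $\Pi$ nor their commutators.

Hence the outer action $\omega\colon\Pi\to\Out(M)$ has finite image. Choose a finite index subgroup $\Pi_0=\prod_JF_i$, with $F_i\le\Lambda_i$, inside the image of the elements just constructed. The centralizer of $M$ in the preimage of $\Pi_0$ is a central extension of $\Pi_0$, with class $e\in H^2(\Pi_0;Z)$.

Its commutator pairings $F_i\times F_j\to Z$ are bilinear, and take finitely many values by Lemma \ref{lem:omega}. So they vanish rationally. They are the mixed K\"unneth components of $e$, so the rational class of $e$ lies in $\bigoplus_iH^2(F_i;Z\otimes\Q)$. Each $F_i$ is a free or surface group, so $\Aut(\Pi_0)$ acts on this sum by signed permutations. Thus $e$ has a finite orbit.

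The automorphisms of $\Pi$ preserving $\Pi_0$ and $\omega$ have finite index in $\Aut(\Pi)$. They act on the set of equivalence classes of extensions of $\Pi$ with kernel $M$ and outer action $\omega$. This set is a torsor under the finitely generated group $H^2(\Pi;Z)$ \cite[IV.6]{Br}. Its restriction map to $H^2(\Pi_0;Z)$ is equivariant, and has finite fibers by the transfer. So the class of $\Gamma$ has a finite orbit. In other words, a finite index subgroup of $\Aut(\Pi)$ lifts to automorphisms of $\Gamma$ fixing $M$ pointwise.

Consider those $\alpha\in\mathcal A(\Gamma)$ which induce an element of this subgroup, and which act on each rigid $\Delta_i$ as conjugation by an element of $\Lambda_i$. They have finite index, by the first paragraph of the proof of Lemma \ref{lem:adm}. Composing such an $\alpha$ with conjugation by an element of $\prod_{i\notin J}\Lambda_i$, we may assume that it is trivial on the rigid $\Delta_i$. Lift its action on $\Pi$ to an automorphism of $\Gamma$ fixing $M$. This lift agrees with $\alpha$ on every $\Delta_i$, so it induces $\alpha$.
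\end{proof}

\section{Main theorems}\label{sec:main}

\begin{theorem}\label{th:main}
There is an algorithm which, given finite presentations of two virtual lattices, decides whether or not they are isomorphic.
\end{theorem}
\begin{proof}
Compute the extensions $\pi\colon\Gamma\to\Gb$ and $\pi'\colon\Gamma'\to\Gb'$ by Lemma \ref{lem:radical}, and sort their factors into loose and rigid ones. Apply Lemma \ref{lem:adm}. If there is no admissible isomorphism $\Gb\to\Gb'$, the answer is no. Otherwise fix one, $\eta$.

The group $\mathcal A(\Gamma')$ acts by composition on the isomorphism classes of extensions over $\Gb'$. Every isomorphism $\Gamma\to\Gamma'$ induces an admissible one, so $\Gamma\cong\Gamma'$ exactly when $\eta\pi$ lies in the orbit of $\pi'$. The stabilizer of $\pi'$ consists of the automorphisms which lift to $\Gamma'$. So the orbit is finite, by Theorem \ref{th:lift}.

Starting from $\pi'$, apply the generators of $\mathcal A(\Gamma')$ repeatedly, and use Theorem \ref{th:ext} to discard repetitions. When no new class appears we have the whole orbit. Compare each of its members with $\eta\pi$, again by Theorem \ref{th:ext}.
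\end{proof}

\begin{corollary}
The homeomorphism problem is solvable for closed triangulated aspherical manifolds of dimension at least five whose fundamental groups are virtual lattices.
\end{corollary}
\begin{proof}
The full Farrell--Jones conjecture holds for lattices in connected Lie groups, and it passes to finite extensions \cite{KLR}. So two such manifolds are homeomorphic exactly when their fundamental groups are isomorphic.
\end{proof}

\begin{theorem}\label{th:comm}
Let $G_0$ be a connected linear semisimple Lie group without compact factors. The commensurability problem for lattices in $G_0$ is solvable.
\end{theorem}
\begin{proof}
Here $R$ is finite and $\Gamma$ is residually finite, so $\Gamma$ is commensurable with the product computed in Lemma \ref{lem:radical}. The factors are canonical up to finite index, so it is enough to compare two explicit lattices $\Lambda\le G$ and $\Lambda'\le G'$. Those in $PSL_2\R$ form two commensurability classes, distinguished by $H_2(L)$. For all others, commensurations are geometric by Theorem \ref{th:rigid}.

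Restrict scalars to make $\Lambda$ a group of rational matrices, and compute its Zariski closure $\mathbf H$ \cite{DJK}. This group is semisimple, and its $\Q$--Lie algebra $\h$ is invariant under geometric commensuration. We use the usual criterion: $\Lambda$ is arithmetic exactly when it preserves a $\Z$--lattice and the noncompact ideals of $\h\otimes\R$ have total dimension $\dim G$. In that case it is commensurable with $\mathbf H(\Z)$. The second condition is computable. For the first, the $\Q$--span of $\Lambda$ is a semisimple algebra, so $\Lambda$ preserves a $\Z$--lattice exactly when all its traces are integers. We search simultaneously for an invariant lattice and a nonintegral trace.

If just one of $\Lambda,\Lambda'$ is arithmetic, they are not commensurable. If both are, they are commensurable exactly when $\h\cong\h'$. Isomorphism of finite dimensional $\Q$--algebras is decidable by a theorem of Sarkisyan \cite{Sar}. (His hypothesis, the Hasse principle for simply connected groups, has since been proved \cite[Chapter 6]{PR}.)

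If neither is arithmetic, then $G$ and $G'$ are rank one factors of $\Ad G_0$. By the Kazhdan--Margulis theorem, all lattices in these finitely many groups have covolume at least some rational $v>0$ depending only on $G_0$. Lemmas \ref{lem:poincare} and \ref{lem:cert} give an upper bound $w$ for the covolumes of $\Lambda$ and $\Lambda'$. If the lattices are commensurable, then after identifying $G$ with $G'$ they have the same commensurator. This is a lattice, by Margulis' criterion \cite{Mar}. So $\Lambda\cap\Lambda'$ has index at most $w/v$ in each. Compare all subgroups up to that index by Theorem \ref{th:geom}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aka} M. Aka, \emph{Arithmetic groups with isomorphic finite quotients}, J. Algebra 352 (2012).
\bibitem{ADY} J.-P. Anker, E. Damek, C. Yacoub, \emph{Spherical analysis on harmonic $AN$ groups}, Ann. Scuola Norm. Sup. Pisa 23 (1996).
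\bibitem{ALM} G. Arzhantseva, J.-F. Lafont, A. Minasyan, \emph{Isomorphism versus commensurability for a class of finitely presented groups}, J. Group Theory 17 (2014); arXiv:1109.2225.
\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, \emph{Algorithms in real algebraic geometry}, Springer (2006).
\bibitem{BCRS} G. Baumslag, F. Cannonito, D. Robinson, D. Segal, \emph{The algorithmic theory of polycyclic-by-finite groups}, J. Algebra 142 (1991).
\bibitem{BCR} M. Bridson, M. Conder, A. Reid, \emph{Determining Fuchsian groups by their finite quotients}, Israel J. Math. 214 (2016).
\bibitem{Br} K. Brown, \emph{Cohomology of groups}, Springer (1982).
\bibitem{DGr} F. Dahmani, D. Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008).
\bibitem{DG1} F. Dahmani, V. Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011).
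\bibitem{DG2} F. Dahmani, V. Guirardel, \emph{Recognizing a relatively hyperbolic group by its Dehn fillings}, Duke Math. J. 167 (2018).
\bibitem{DJK} H. Derksen, E. Jeandel, P. Koiran, \emph{Quantum automata and algebraic groups}, J. Symbolic Comput. 39 (2005).
\bibitem{GR} H. Garland, M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970).
\bibitem{Gel} T. Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. 661 (2011).
\bibitem{Geng} A. Geng, \emph{When are radicals of Lie groups lattice-hereditary?}, New York J. Math. 21 (2015).
\bibitem{GS} F. Grunewald, D. Segal, \emph{Some general algorithms I, II}, Ann. of Math. 112 (1980).
\bibitem{KLR} H. Kammeyer, W. L\"uck, H. R\"uping, \emph{The Farrell--Jones conjecture for arbitrary lattices in virtually connected Lie groups}, Geom. Topol. 20 (2016).
\bibitem{Man} J. Manning, \emph{Algorithmic detection and description of hyperbolic structures on closed 3--manifolds with solvable word problem}, Geom. Topol. 6 (2002).
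\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).
\bibitem{Mos} G. D. Mostow, \emph{Arithmetic subgroups of groups with radical}, Ann. of Math. 93 (1971).
\bibitem{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press (1994).
\bibitem{Pra} G. Prasad, \emph{Strong rigidity of $\Q$-rank 1 lattices}, Invent. Math. 21 (1973).
\bibitem{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer (1972).
\bibitem{Ril} R. Riley, \emph{Applications of a computer implementation of Poincar\'e's theorem on fundamental polyhedra}, Math. Comp. 40 (1983).
\bibitem{Sar} R. A. Sarkisyan, \emph{Algorithmic questions for linear algebraic groups I, II}, Mat. Sb. 113 (1980).
\bibitem{SS} P. Scott, H. Short, \emph{The homeomorphism problem for closed 3--manifolds}, Algebr. Geom. Topol. 14 (2014).
\bibitem{Seg1} D. Segal, \emph{Polycyclic groups}, Cambridge University Press (1983).
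\bibitem{Seg2} D. Segal, \emph{Decidable properties of polycyclic groups}, Proc. London Math. Soc. 61 (1990).
\bibitem{Sela} Z. Sela, \emph{The isomorphism problem for hyperbolic groups I}, Ann. of Math. 141 (1995).
\bibitem{Wh} J. H. C. Whitehead, \emph{Combinatorial homotopy II}, Bull. Amer. Math. Soc. 55 (1949).
\bibitem{Xu} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\C)$}, arXiv:2608.07350.
\bibitem{Zim} B. Zimmermann, \emph{Zur Klassifikation h\"oherdimensionaler Seifertscher Faserr\"aume}, London Math. Soc. Lecture Note Ser. 95 (1985).
\end{thebibliography}
\end{document}
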